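# Improved Error Bounds of Product Formulas for Pauli and Electronic Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** A product (Trotter) formula simulates a Hamiltonian $H$ by sweeping cyclically through its $K$ terms. The general error bounds sum the norms of the terms or of their commutators. For Pauli terms, the resulting number of steps can exceed $\|H\|t$ by a factor $\sqrt K$. We remove this loss. Every Pauli Hamiltonian has an efficiently computable order of its terms in which a $p$th-order formula reaches spectral-norm error $\epsilon$ in $O(\log K\cdot(\|H\|t)^{1+1/p}\epsilon^{-1/p})$ steps. At first order, no ordering avoids the factor $\log K$ in the one-step error, and a bad ordering costs a factor $K$. For electrons with an arbitrary real two-body interaction, the number of steps depends on the basis size only through logarithms and the operator norms of the one- and two-body parts. We also obtain a block encoding with nearly optimal size and normalization. The main tool is a multilinear form of the triangular truncation estimate that Sun and Hong used for cyclic coordinate descent.

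## 1 Introduction

We want to implement $e^{-itH}$, up to error $\epsilon$ in the spectral norm $\|\cdot\|$, for an $n$-qubit Hamiltonian

$$H=\sum_{j=1}^K H_j,\qquad H_j=c_jP_j. \tag{1}$$

Here $K\ge2$, the $c_j$ are real, and the $P_j\in\{I,X,Y,Z\}^{\otimes n}$ are distinct Pauli strings. The oldest method for this task [1] applies one term at a time.

> **Algorithm 1: The Product Formula**
>
> Fix an order of the terms. For each sweep $s=1,\dots,\Upsilon$, fix a real weight $b_s$ and a direction (forward or backward). Set $\tau=t/r$ and repeat the following step $r$ times:
>
> For $s=1,\dots,\Upsilon$, apply $e^{-ib_s\tau H_j}$ for every $j$, going through the terms in the direction of sweep $s$.

Let $S(\tau)$ be the unitary of one step, and put $b:=\sum_s|b_s|$. The formula has order $p\ge1$ if $S(\tau)=e^{-i\tau H}+O(\tau^{p+1})$ for all Hermitian terms. A single sweep with $b_1=1$ has order one, and Suzuki [2] constructed formulas of every even order. Constants in $O(\cdot)$ may depend on the formula, and step counts are rounded up.

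The standard error bound is the commutator bound of Childs, Su, Tran, Wiebe and Zhu [3]. Stronger bounds hold for typical input states [4, 5] and for Hamiltonians with independent random coefficients [4]. Random permutations of the terms [6] and random sampling of the terms (qDRIFT) [7] also help, with guarantees that are still stated through the sizes of the individual terms. The choice of a fixed order has been studied mainly by heuristics and experiments [8, 9].

The same sizes govern qubitization [10] when $H$ is encoded as a linear combination of unitaries (LCU). Loaiza et al. [11] show that half the spectral range of $H$ is a lower bound on the normalization of any LCU, and they search for decompositions that approach it. For $d$-sparse Hamiltonians given by oracles, Low [12] obtains a dependence on $\|H\|$ at the price of a factor $\sqrt d$.

To make the comparison concrete, put $\lambda:=\sum_j|c_j|$. The bound of [3] is

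$$\|S(\tau)-e^{-i\tau H}\|=O(\alpha_p\tau^{p+1}),\qquad \alpha_p:=\sum_{j_0,\dots,j_p}\big\|[H_{j_p},\dots[H_{j_1},H_{j_0}]]\big\|\le2^p\lambda^{p+1}. \tag{2}$$

Since $\sum_jc_j^2=2^{-n}\operatorname{tr}H^2$, we have $\|H\|\le\lambda\le\sqrt K\|H\|$. Section 2.1 gives an example with $\lambda=\sqrt K\|H\|$ and $\alpha_p\ge\lambda^{p+1}/2$. There, (2) asks for more than $\sqrt K$ times as many steps as the energy scale of $H$ suggests.

A similar gap arises in quantum chemistry. For $\eta$ electrons with one-body part $h$ and a *diagonal* two-body part $V$, Su, Huang and Campbell [13] proved the nearly tight one-step bound

$$O\big((\|h\|+\eta\|V\|)^{p-1}\,\|h\|\,\|V\|\,\eta^2\,\tau^{p+1}\big). \tag{3}$$

Their formula exponentiates each of the two parts exactly. It therefore does not cover molecular Hamiltonians in a general orbital basis, where the interaction has $\Theta(N^4)$ noncommuting terms for $N$ orbitals. Experiments on such Hamiltonians suggest that the error is not driven by $N$ [14].

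Both gaps lead to one question: can a term-by-term product formula be made to depend on operator norms alone, with no polynomial loss in the number of terms? To our knowledge this has been open, and we answer it affirmatively.

### 1.1 Summary of Contributions

We sort the terms by a linear hash of their Pauli strings and leave Algorithm 1 otherwise unchanged. All our guarantees are deterministic and hold for worst-case input states.

- **Pauli Hamiltonians** (Theorem 2.1). The one-step error is $O(\log^pK\cdot(\|H\|\tau)^{p+1})$. For $p=1$ this is optimal up to a constant, even among all orderings.
- **Interacting electrons** (Theorem 3.1). For any real two-body interaction, the one-step error is $O(\log^pN\cdot\eta(\|h\|+\eta\|V\|)^{p+1}\tau^{p+1})$. This extends the scaling of (3) beyond diagonal interactions.
- **Local Hamiltonians** (Theorem 3.2). The bound of [3] for $k$-local Hamiltonians uses the sum of the norms of the terms at a qubit. We replace it by the norm of their sum.
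- **Block encodings** (Theorem 4.1). Every Hamiltonian (1) has a block encoding with normalization close to $\|H\|$ and size nearly linear in $K$.

Table 1 compares gate counts. We write $T:=\|H\|t\ge1$, and we suppress logarithms and the largest weight of a Pauli string.

**Table 1: Gate counts for simulating (1)**

| Method | General bound | When $\lambda=\sqrt K\lVert H\rVert$ | Ancillas |
|---|---|---|---|
| Product formula, any order [3] | $K\alpha_p^{1/p}t^{1+1/p}\epsilon^{-1/p}$ | up to $K^{3/2+1/(2p)}T(T/\epsilon)^{1/p}$ | 0 |
| qDRIFT [7] | $\lambda^2t^2/\epsilon$ | $KT^2/\epsilon$ | 0 |
| LCU and qubitization [10] | $K\lambda t$ | $K^{3/2}T$ | $O(\log K)$ |
| Theorem 2.1 | $KT(T/\epsilon)^{1/p}$ | $KT(T/\epsilon)^{1/p}$ | 0 |
| Corollary 4.1 | $KT$ | $KT$ | $O(\log\log(T/\epsilon))$ |

The guiding idea comes from Sun and Hong [15]. They observed that the error caused by updating $K$ blocks one after another is the triangular truncation of a globally bounded operator. Since truncation costs only a factor $O(\log K)$ [16, 17], a triangle inequality over the blocks can be avoided.

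Trotter error terms are also sums over ordered indices, but two further ingredients are needed. The truncation estimate must be multilinear, and the order must be chosen so that the relevant global operators have norm $\|H\|$. We prove the estimate by writing truncation as an average, as in Bhatia [18]. We choose the order by hashing Pauli strings according to their commutation relations, a device used for noise learning in [19].

## 2 Improved Bounds of Product Formulas for Pauli Hamiltonians

Identify a Pauli string $P\propto X^xZ^z$ with the vector $v(P)=(x,z)\in\mathbb F_2^{2n}$. Put

$$\mu:=\lfloor2\log_2K\rfloor,\qquad G:=\mathbb F_2^\mu,\qquad \nu:=b(\mu+1)=O(\log K),$$

and order $G$ lexicographically.

> **Algorithm 2: The Sorted Product Formula**
>
> Find a linear map $\phi:\mathbb F_2^{2n}\to G$ that is injective on $v(P_1),\dots,v(P_K)$. Sort the terms by their labels $\phi(v(P_j))$, and run Algorithm 1.

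Let $H_g$ be the term with label $g\in G$, or $0$ if there is none. For $\chi\in G$ and $m\ge0$, define

$$H^\chi:=\sum_{g\in G}(-1)^{\chi\cdot g}H_g,\qquad \beta_m:=\max_{\chi_0,\dots,\chi_m\in G}\big\|[H^{\chi_m},\dots[H^{\chi_1},H^{\chi_0}]]\big\|. \tag{4}$$

The proof has three parts:

1. Show that every $H^\chi$ is unitarily equivalent to $H$.
2. Bound the Taylor coefficients of the error by the numbers $\beta_m$, using triangular truncation.
3. Bound the Taylor remainder and sum the series.

**Lemma 2.1.** *Given at most $K$ distinct vectors in $\mathbb F_2^d$, a linear map $\phi:\mathbb F_2^d\to G$ that is injective on them can be found deterministically in time polynomial in $K$ and $d$. Moreover, in Algorithm 2 each $H^\chi$ equals $R_\chi HR_\chi$ for some Pauli string $R_\chi$.*

*Proof.* There are fewer than $K^2/2$ pairwise differences, and all are nonzero. A uniformly random linear functional is nonzero on each of them with probability $1/2$. We find a functional that is nonzero on at least half of them by fixing its coefficients one at a time, never decreasing the conditional expectation of the count. Each conditional probability is $0$, $1/2$ or $1$ and is easy to compute.

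Repeat this on the differences that remain. Since $2^\mu>K^2/2$, none remains after $\mu$ rounds. The $\mu$ functionals form $\phi$.

For the second claim, $v\mapsto\chi\cdot\phi(v)$ is a linear functional on $\mathbb F_2^{2n}$. It is therefore the symplectic product with $v(R_\chi)$ for some Pauli string $R_\chi$. This means that $R_\chi P_jR_\chi=(-1)^{\chi\cdot\phi(v(P_j))}P_j$ for every $j$. **Q.E.D.**

The next three lemmas do not use the Pauli structure. They hold for any Hermitian matrices $(H_g)_{g\in G}$ with sum $H$, at most $K$ of them nonzero, swept in the order of their labels.

Every function $f:G^{m+1}\to\mathbb C$ has a Fourier expansion

$$f(g_0,\dots,g_m)=\sum_{\chi_0,\dots,\chi_m}\hat f(\chi_0,\dots,\chi_m)\prod_{l=0}^m(-1)^{\chi_l\cdot g_l}.$$

Put $\|f\|_W:=\sum|\hat f|$. This norm satisfies $\|ff'\|_W\le\|f\|_W\|f'\|_W$.

**Lemma 2.2** (multilinear triangular truncation). *For every multilinear matrix-valued map $\Phi$,*

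$$\Big\|\sum_{g_0,\dots,g_m}f(g_0,\dots,g_m)\,\Phi(H_{g_0},\dots,H_{g_m})\Big\|\le\|f\|_W\max_{\chi_0,\dots,\chi_m}\|\Phi(H^{\chi_0},\dots,H^{\chi_m})\|. \tag{5}$$

*Furthermore,*

$$\|\mathbf 1[g=g']\|_W\le1,\qquad \|\mathbf 1[g<g']\|_W\le\mu. \tag{6}$$

*The bounds (6) also hold when one of $g,g'$ is held fixed.*

*Proof.* Insert the Fourier expansion of $f$ and use multilinearity. The sum in (5) becomes $\sum\hat f(\chi_0,\dots,\chi_m)\Phi(H^{\chi_0},\dots,H^{\chi_m})$, which proves (5).

The indicator of one affine equation $\ell=0$ over $\mathbb F_2$ is $(1+(-1)^\ell)/2$, which has norm at most one. By submultiplicativity, the same holds for any system of affine equations. This covers $\mathbf 1[g=g']$. Splitting by the first bit at which $g$ and $g'$ differ gives

$$\mathbf 1[g<g']=\sum_{u=1}^{\mu}\mathbf 1\big[g(l)=g'(l)\text{ for all }l<u,\ \ g(u)=0,\ \ g'(u)=1\big].$$

Each summand is the indicator of an affine system, also when $g$ or $g'$ is fixed. **Q.E.D.**

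Taking $H_g=|g\rangle\langle g|$ and $\Phi(B,C)=BAC$ recovers the logarithmic bound on the triangular part of a matrix $A$, which is the estimate used in [15].

Now list the exponentials of one step in the order in which they act:

$$S(\tau)=U_M\cdots U_1,\qquad U_j=e^{-i\tau A_j},\qquad A_j=b_{s(j)}H_{g(j)}.$$

Here $j\mapsto(s(j),g(j))$ runs through all pairs of a sweep and a label. Define

$$E_0(\tau):=0,\qquad E_j(\tau):=U_jE_{j-1}(\tau)U_j^{-1}+A_j. \tag{7}$$

The product rule gives $iS'(\tau)=E_M(\tau)S(\tau)$. We write $E_j(\tau)=\sum_{m\ge0}(-i\tau)^mE_{j,m}$ and $\operatorname{ad}_AB:=[A,B]$.

**Lemma 2.3** (Taylor coefficients). *For all $m\ge0$, all $0\le l<q$ and all $1\le j\le M$,*

$$\|E_{M,m}\|\le b\,\nu^m\beta_m,\qquad \big\|\operatorname{ad}_{A_j}^{\,q-l}E_{j-1,l}\big\|\le|b_{s(j)}|\,\nu^q\beta_q. \tag{8}$$

*Proof.* Expanding each conjugation in (7) gives

$$E_{j,m}=\sum_{j_0<j_1\le\dots\le j_m\le j}\omega(j_1,\dots,j_m)\,\operatorname{ad}_{A_{j_m}}\cdots\operatorname{ad}_{A_{j_1}}A_{j_0}. \tag{9}$$

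Here $1/\omega$ is the product of the factorials of the multiplicities among $j_1,\dots,j_m$. Thus $0<\omega\le1$, and $\omega$ depends only on which consecutive indices are equal.

Take $j=M$, fix the sweeps $s_u=s(j_u)$, and view the coefficient in (9) as a function of the labels $g_u=g(j_u)$. Each of the $m$ consecutive pairs falls into one of two cases.

- If $s_{u-1}<s_u$, then $j_{u-1}<j_u$ holds with no condition on the labels.
- If $s_{u-1}=s_u$, then either the indices are equal or they are strictly ordered. Equality gives the factor $\mathbf 1[g_{u-1}=g_u]$. Strict order gives $\mathbf 1[g_{u-1}<g_u]$ or $\mathbf 1[g_u<g_{u-1}]$, according to the direction of the sweep.

Sum over the patterns of equalities and use (6). The coefficient function then has norm at most $(\mu+1)^m\prod_{u=0}^m|b_{s_u}|$. Summing over the sweeps gives at most $b^{m+1}(\mu+1)^m=b\nu^m$. Applying (5) to the nested commutator proves the first bound.

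For the second bound, apply the same argument to $E_{j-1,l}$. Once $s_l$ is fixed, the extra condition $j_l<j$ is either constant or a comparison of $g_l$ with the fixed label $g(j)$. It costs a factor of at most $\mu$. Each of the $q-l$ outer copies of $A_j$ can be written as $b_{s(j)}\sum_g\mathbf 1[g=g(j)]H_g$, and costs a factor $|b_{s(j)}|$. The coefficient function on $G^{q+1}$ therefore has norm at most

$$|b_{s(j)}|^{q-l}\,b\nu^l\mu\le|b_{s(j)}|\,\nu^q,$$

and (5) applies again. **Q.E.D.**

In the remainder we can afford a triangle inequality over the terms, because the order $q$ of the expansion may be taken large.

**Lemma 2.4** (one-step error). *For a formula of order $p$, every integer $q\ge p$ and every $\tau\ge0$,*

$$\|S(\tau)-e^{-i\tau H}\|\le b\tau\left(\sum_{m=p}^{q-1}\frac{(\nu\tau)^m\beta_m}{m+1}+2K\,\frac{(\nu\tau)^q\beta_q}{q+1}\right). \tag{10}$$

*Proof.* Let $\rho_j(\tau):=E_j(\tau)-\sum_{m<q}(-i\tau)^mE_{j,m}$. By (7),

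$$\rho_j=U_j\rho_{j-1}U_j^{-1}+\sum_{l<q}(-i\tau)^l\Big(U_jE_{j-1,l}U_j^{-1}-\sum_{u<q-l}\frac{(-i\tau)^u}{u!}\operatorname{ad}_{A_j}^uE_{j-1,l}\Big).$$

Unitary conjugation preserves the norm. Hence Taylor's theorem bounds the expression in large parentheses by $\tau^{q-l}\|\operatorname{ad}_{A_j}^{q-l}E_{j-1,l}\|/(q-l)!$. Using (8) and $\sum_{u\ge1}1/u!<2$, we get

$$\|\rho_j\|\le\|\rho_{j-1}\|+2|b_{s(j)}|(\nu\tau)^q\beta_q.$$

If $A_j=0$, then $\rho_j=\rho_{j-1}$. Each sweep has at most $K$ nonzero terms, so $\|\rho_M\|\le2bK(\nu\tau)^q\beta_q$.

Since $S$ is analytic and has order $p$, we have $E_M(\tau)=iS'(\tau)S(\tau)^{-1}=H+O(\tau^p)$. Thus $E_{M,0}=H$, and $E_{M,m}=0$ for $1\le m<p$. Together with (8), this gives

$$\|E_M(\tau)-H\|\le b\sum_{m=p}^{q-1}(\nu\tau)^m\beta_m+2bK(\nu\tau)^q\beta_q.$$

Finally, the derivative of $e^{i\tau H}S(\tau)$ is $ie^{i\tau H}(H-E_M(\tau))S(\tau)$. Integrating its norm from $0$ to $\tau$ proves (10). **Q.E.D.**

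We can now state the main theorem.

**Theorem 2.1.** *Run Algorithm 2 on any Hamiltonian (1) with a formula of order $p$. If $4\nu\|H\|\tau\le1$, then*

$$\|S(\tau)-e^{-i\tau H}\|\le b\,\|H\|\tau\,\big(2\nu\|H\|\tau\big)^p. \tag{11}$$

*Consequently, $\|S(t/r)^r-e^{-itH}\|\le\epsilon$ whenever*

$$r\ \ge\ 2\nu\|H\|t\,\max\Big\{2,\ \big(b\|H\|t/\epsilon\big)^{1/p}\Big\}. \tag{12}$$

*Proof.* By Lemma 2.1, $\|H^\chi\|=\|H\|$ for all $\chi$, so $\beta_m\le2^m\|H\|^{m+1}$. Put $y:=2\nu\|H\|\tau\le1/2$. Then $(\nu\tau)^m\beta_m\le\|H\|y^m$.

Let $q\to\infty$ in (10). The last term vanishes, and $\sum_{m\ge p}y^m/(m+1)\le y^p$. This proves (11). The error of $r$ unitary steps is at most $r$ times the error of one step, which gives (12). **Q.E.D.**

Compared with the worst case of (2), the theorem replaces $\lambda$ by $\|H\|$ at the cost of one factor $\log K$ in the number of steps. Since (2) holds in every order, it remains available after sorting.

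The order depends on the strings $P_j$ but not on their coefficients, and choosing $r$ requires only an upper bound on $\|H\|$. Adding a multiple of the identity changes $S(\tau)$ and $e^{-i\tau H}$ by the same phase. Hence $\|H\|$ may be replaced by half the spectral range, which is the quantity identified in [11].

**Remark 2.1.** For arbitrary Hermitian terms in an arbitrary order, label each term by its position. The same proof gives (11) with $\beta_0$ in place of $\|H\|$. If all terms are positive semidefinite, then $-H\preceq H^\chi\preceq H$, so (11) holds in every order.

### 2.1 Discussion on the Ordering and the Factor $\log K$

Neither the sorting nor the logarithm can be dropped from Theorem 2.1. For a single sweep in a given order, define

$$\mathcal E:=\lim_{\tau\to0}\tau^{-2}\|S(\tau)-e^{-i\tau H}\|.$$

In the sorted order, (11) gives $\mathcal E\le(4\log_2K+2)\|H\|^2$.

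**Proposition 2.1.**

1. *For every even $K$, there is a Hamiltonian (1) with $\|H\|=1$ for which $\mathcal E\ge\frac1\pi\ln\frac{2K}\pi$ in every order.*
2. *For every $K=2^{2m+1}$ with $m\ge1$, there is a Hamiltonian (1) with $\|H\|=1$, $\lambda=\sqrt K$ and $\alpha_p\ge\lambda^{p+1}/2$ for which $\mathcal E\ge K/8$ in some order.*

The proof is in the Appendix. Thus, over Hamiltonians of norm one, the worst-case first-order error constant is $\Theta(\log K)$ for the best order and $\Theta(K)$ for the worst order. In particular, no bound that ignores the order can imply Theorem 2.1.

## 3 Improved Bounds for Electronic and Local Hamiltonians

In a many-body system $\|H\|$ grows with the number of particles, whereas the step size should be set by the energy of a single particle. We obtain such bounds by using the commutator structure of $\beta_m$. These numbers are now bounded only by factorials, so we stop the expansion at a logarithmic order. A similar truncation is used for the Floquet–Magnus expansion in [20].

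**Lemma 3.1.** *In the setting of Lemma 2.4, suppose that $\beta_m\le(m+1)!\,\Gamma\,\Theta^m$ for all $m\ge1$, where $\Gamma,\Theta>0$. Let $q:=p+\lceil\log_2K\rceil$. If $2q\nu\Theta\tau\le1$, then*

$$\|S(\tau)-e^{-i\tau H}\|\le4b\,p!\,\Gamma\tau\,(\nu\Theta\tau)^p.$$

*Hence the total error is at most $\epsilon$ whenever $r\ge\nu\Theta t\max\{2q,\ (4b\,p!\,\Gamma t/\epsilon)^{1/p}\}$.*

*Proof.* Put $u_m:=m!(\nu\Theta\tau)^m$. For $m<q$ we have $u_{m+1}\le u_m/2$. So (10) is at most

$$b\tau\Gamma\big(2u_p+2K2^{p-q}u_p\big)\le4b\tau\Gamma u_p.$$

Multiplying by $r$ gives the second claim. **Q.E.D.**

### 3.1 Interacting Electrons in an Arbitrary Basis

The general electronic Hamiltonian on $N\ge2$ spin orbitals is

$$H=\sum_{i,j}h_{ij}\,a_i^\dagger a_j+\frac12\sum_{i,j,k,l}V_{ij,kl}\,a_i^\dagger a_j^\dagger a_la_k. \tag{13}$$

Here $h$ is a real symmetric matrix on $\mathbb C^N$, and $V$ is a real symmetric matrix on $\mathbb C^N\otimes\mathbb C^N$ that commutes with the swap. This covers the molecular Hamiltonian in any real orthonormal basis.

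The $\eta$-electron space $\mathcal H_\eta$ is the antisymmetric subspace of $(\mathbb C^N)^{\otimes\eta}$. On this space, $H$ acts as

$$\sum_{u=1}^\eta h^{(u)}+\sum_{u<u'}V^{(u,u')}, \tag{14}$$

where the superscripts name the particles acted on.

The Jordan–Wigner transformation puts (13) in the form (1) with $K=O(N^4)$. The *flip pattern* of a string $P\propto X^xZ^z$ is the vector $x\in\mathbb F_2^N$. In this subsection we apply Lemma 2.1 to the distinct flip patterns and sort the terms by $\phi(x)$, breaking ties arbitrarily. Each gate of Algorithm 1 is still a single Pauli rotation.

**Theorem 3.1.** *Let $J:=\|h\|+(\eta-1)\|V\|$ and $q:=p+\lceil\log_2K\rceil$. In the order just described, if $4q\nu J\tau\le1$, then*

$$\big\|\big(S(\tau)-e^{-i\tau H}\big)\big|_{\mathcal H_\eta}\big\|\le4b\,p!\,\eta J\tau\,(2\nu J\tau)^p. \tag{15}$$

*Consequently, the total error on $\mathcal H_\eta$ is at most $\epsilon$ with*

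$$r=O\Big(Jt\log N\,\big[\log N+(\eta Jt/\epsilon)^{1/p}\big]\Big).$$

*Proof.* First we reduce to the setting of Lemma 2.4. Let $H_g$ be the sum of the terms with label $g$, all of which have the same flip pattern $x$. Since $H$ is real symmetric, each of its strings contains an even number of $Y$ factors. Two such strings with the same flip pattern anticommute at an even number of sites, so they commute. The consecutive rotations with label $g$ in sweep $s$ therefore multiply to exactly $e^{-ib_s\tau H_g}$.

The matrix $H_g$ consists of those entries of $H$ that join two occupation strings differing by $x$. So $H_g$ preserves the particle number, and we may restrict every operator to $\mathcal H_\eta$.

Second, we identify $H^\chi$. With $z:=\phi^{\mathsf T}\chi$, we have $H^\chi=Z^zHZ^z$. On $\mathcal H_\eta$ the string $Z^z$ acts as $D^{\otimes\eta}$, where $D=\operatorname{diag}((-1)^{z_i})$. Hence $H^\chi$ is again of the form (14), with $DhD$ and $(D\otimes D)V(D\otimes D)$ in place of $h$ and $V$. These matrices have the same norms as $h$ and $V$.

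Third, we bound $\beta_m$. We work on all of $(\mathbb C^N)^{\otimes\eta}$, which can only increase norms. In each $H^\chi$, the norms of the summands acting on a given particle add up to $J$. So if $B$ acts on at most $k$ particles, then $[H^\chi,B]$ is a sum of operators that each act on at most $k+1$ particles, and their norms add up to at most $2kJ\|B\|$.

The operator $H^{\chi_0}$ is a sum of operators on at most two particles, with norms adding up to at most $\eta J$. By induction,

$$\beta_m\le\eta J\prod_{k=2}^{m+1}(2kJ)=(m+1)!\,\eta J\,(2J)^m.$$

Apply Lemma 3.1 with $\Gamma=\eta J$ and $\Theta=2J$. **Q.E.D.**

When $\|h\|$ and $\eta\|V\|$ are comparable, (15) agrees with (3) up to the factor $\log^pN$. It needs neither a diagonal interaction nor exact exponentials of the two parts.

The quantity $J$ is also invariant under orbital rotations, unlike entrywise norms. For example, if $h$ is a normalized symmetric Hadamard matrix and $V=h\otimes h$, then $\|h\|=\|V\|=1$, while the absolute row sums are $\sqrt N$ and $N$.

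### 3.2 Local Qubit Hamiltonians

Now suppose that every $P_j$ has weight at most a constant $k$. Let $H_{(i)}$ be the sum of the terms that act nontrivially on qubit $i$, and put

$$J:=\max_i\|H_{(i)}\|,\qquad J_1:=\max_i\sum_{j:\,P_j\text{ acts on }i}|c_j|.$$

The bound of [3] is $r=O(J_1t(\lambda t/\epsilon)^{1/p})$. To replace $J_1$ by $J$, we need a commutator inequality. Kuwahara [21] proved one with $J_1$. We strengthen it by averaging over product bases, a standard device (see, e.g., [22]).

**Lemma 3.2.** *There is a constant $C_k$ such that $\|[H,B]\|\le C_kJd\,\|B\|$ for every linear combination $B$ of Pauli strings of weight at most $d$.*

*Proof.* Let $H^{[w]}$ be the part of $H$ of weight exactly $w$. For $0\le y\le1$, the operator $\sum_wy^wH_{(i)}^{[w]}$ is the image of $H_{(i)}$ under a product of depolarizing channels, so its norm is at most $J$. Lagrange interpolation at $k+1$ fixed points then gives $\|H_{(i)}^{[w]}\|\le C'_kJ$.

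Choose one of $X,Y,Z$ independently and uniformly for each qubit. Let $F$ be the diagonal part of $H^{[w]}$ in the corresponding product eigenbasis. A string of weight $w$ survives with probability $3^{-w}$, so $H^{[w]}=3^w\,\mathbb EF$.

Taking the diagonal part does not increase the norm. Therefore flipping one bit of a basis state changes the diagonal entry of $F$ by at most $2C'_kJ$. In the same basis, $B$ only joins states at Hamming distance at most $d$.

For unit vectors $\psi,\psi'$, it follows that $f(s):=\langle\psi|e^{isF}Be^{-isF}|\psi'\rangle$ is a finite sum of exponentials with frequencies in $[-\omega,\omega]$, where $\omega=2C'_kJd$. Bernstein's inequality [23] states that any such sum satisfies $|f'(0)|\le\omega\sup_{s\in\mathbb R}|f(s)|$. Hence $\|[F,B]\|\le2C'_kJd\|B\|$. Average over the basis, multiply by $3^w$, and sum over $1\le w\le k$. **Q.E.D.**

**Theorem 3.2.** *For a $k$-local Hamiltonian on $n\ge2$ qubits, Algorithm 2 reaches error $\epsilon$ with*

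$$r=O\Big(Jt\log n\,\big[\log n+(\|H\|t/\epsilon)^{1/p}\big]\Big),$$

*where the constant depends only on $k$ and the formula.*

*Proof.* By Lemma 2.1, each $H^\chi$ is a Pauli conjugate of $H$. It is therefore $k$-local, with the same norm and the same $J$. A nested commutator of $l$ such operators contains only strings of weight at most $lk$. Lemma 3.2 gives $\beta_m\le m!\,(kC_kJ)^m\|H\|$. Apply Lemma 3.1, noting that $\log K=O(\log n)$. **Q.E.D.**

We always have $J\le J_1$, and for $k\ge3$ the ratio can be polynomial. For instance, give all strings of weight $k$ independent random signs. Then $J_1$ is of order $n^{k-1}$, while matrix concentration [24] gives $J=O(n^{k/2})$ with high probability. Savings of this kind were known for random coefficients [4]. Theorem 3.2 provides them for every Hamiltonian with small $J$.

## 4 Block Encodings and High-Precision Simulation

A unitary $U$ is a *block encoding* of $H$ with normalization $\alpha$ and error $\delta'$ if

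$$\big\|\alpha\,(\langle0|\otimes I)\,U\,(|0\rangle\otimes I)-H\big\|\le\delta'.$$

The usual LCU construction has $\alpha=\lambda$. We reduce $\alpha$ to nearly $\|H\|$ by numerically differentiating a single sorted sweep at $\tau=0$. Taking linear combinations of product formulas goes back to Childs and Wiebe [25].

We use M. Riesz's interpolation formula [26, Ch. X]. For every trigonometric polynomial $f$ of degree at most $d$,

$$f'(0)=\sum_{l=1}^{2d}\gamma_lf(\theta_l),\qquad \theta_l=\frac{(2l-1)\pi}{2d},\qquad \gamma_l=\frac{(-1)^{l+1}}{4d\sin^2(\theta_l/2)}, \tag{16}$$

and $\sum_l|\gamma_l|=d$.

**Theorem 4.1.** *Let $\Lambda\ge\|H\|$, let $0<\delta\le1/4$, and let $w$ be the largest weight of a string in (1). One can construct in polynomial time a block encoding of $H$ with error $\delta\Lambda$ and normalization $O(\Lambda\log K\log(1/\delta))$. It uses $O(K(w+\log(1/\delta)))$ one- and two-qubit gates and $\log_2\log_2(1/\delta)+O(1)$ ancillas.*

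*Proof.* Let $S(\tau)=\sum_m(-i\tau)^mS_m$ be a single forward sweep of Algorithm 2. Then $S_1=H$, and with $\omega$ as in (9),

$$S_m=\sum_{g_1\le\dots\le g_m}\omega(g_1,\dots,g_m)\,H_{g_m}\cdots H_{g_1}.$$

Split this sum by the pattern of equalities, and apply Lemma 2.2 with $\Phi$ the matrix product. This gives $\|S_m\|\le(\mu+1)^{m-1}\Lambda^m$ for $m\ge1$.

Put $\tau_0:=1/(2(\mu+1)\Lambda)$, and let $Q$ be the Taylor polynomial of $S$ of degree $d$. Then $\|S(\tau)-Q(\tau)\|\le2^{1-d}\Lambda\tau_0$ for $|\tau|\le\tau_0$. Apply (16) entrywise to $f(\theta)=Q(\tau_0\sin\theta)$, for which $f'(0)=-i\tau_0H$. We obtain

$$\Big\|H-\frac i{\tau_0}\sum_{l=1}^{2d}\gamma_l\,S(\tau_0\sin\theta_l)\Big\|\le d\,2^{1-d}\Lambda.$$

Choose $d=O(\log(1/\delta))$ to be a power of two with $d2^{1-d}\le\delta$.

The circuit prepares $\sum_l\sqrt{|\gamma_l|/d}\,|l\rangle$ on $\log_2(2d)$ ancillas. It then applies $i\operatorname{sgn}(\gamma_l)S(\tau_0\sin\theta_l)$ controlled on $l$, and finally undoes the preparation. This is a block encoding with normalization $d/\tau_0=2d(\mu+1)\Lambda$.

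The controlled sweep consists of $K$ Pauli rotations whose angles depend on $l$. Each is conjugated to a rotation of one qubit by $O(w)$ Clifford gates. A rotation whose angle is selected among $2d$ values takes $O(d)$ gates and no further ancillas [27]. The state preparation and the phases also take $O(d)$ gates. **Q.E.D.**

Both parameters are optimal in the worst case, up to logarithms. The normalization is always at least $\|H\|-\delta\Lambda$.

For the size, take $K=2^n$ and $\Lambda=1$, and consider the $2^K$ diagonal matrices with entries $\pm1$. Each has at most $K$ Pauli terms, and any two are at distance $2$. Given a circuit with $s$ gates and normalization $\alpha\ge1$, round every gate to precision $1/(4s\alpha)$. There are only $(2ns\alpha)^{O(s)}$ rounded circuits, and each serves at most one of these matrices. So some matrix requires $s=\Omega(K/\log(K\alpha))$.

**Corollary 4.1.** *Let $\Lambda t\ge1$, $0<\epsilon\le1/2$ and $\ell:=\log_2(2\Lambda t/\epsilon)$. Then $e^{-itH}$ has a block encoding with normalization one and error $\epsilon$ that uses $O(K\Lambda t\,(w+\ell)\,\ell\log K)$ gates and $O(\log\ell)$ ancillas.*

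*Proof.* We use the robust simulation theorem of Gilyén, Su, Low and Wiebe [28]. Its input is a block encoding of $H$ with normalization $\alpha$, error $\epsilon/(2t)$ and $a$ ancillas. It produces the required encoding of $e^{-itH}$ with $O(\alpha t+\log(1/\epsilon))$ calls to that encoding or its inverse, possibly controlled. It needs $O(a)$ further gates per call and $O(1)$ further ancillas. Apply it to Theorem 4.1 with $\delta=\epsilon/(2\Lambda t)$. **Q.E.D.**

## 5 Conclusion

After the terms of a Pauli Hamiltonian are sorted by a linear hash, each Taylor coefficient of the error generator $E_M(\tau)-H$ is a combination of nested commutators of conjugates of $H$. Triangular truncation shows that the total weight at each fixed order is polylogarithmic in $K$. As a result, the number of Trotter steps is governed by operator norms: by $\|H\|$ in general, and by the energy of one particle or one qubit for electronic and local Hamiltonians.

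We have not determined whether the power $\log^pK$ in (11) is necessary for $p\ge2$. Our comparisons concern total gate counts with few ancillas, and we make no claim about circuit depth or about algorithms that use polynomially many ancillas.

## Appendix: Proof of the Tightness Results

Number the terms in the order in which they act. Expanding to second order in $\tau$ gives

$$\mathcal E=\frac12\Big\|\sum_{j<l}[H_l,H_j]\Big\|.$$

**Proof of Proposition 2.1, part 1.** Take $K$ pairwise anticommuting Pauli strings, such as the Jordan–Wigner Majorana operators on $K/2$ qubits. Put $H=K^{-1/2}\sum_jP_j$, so that $H^2=I$. In every order,

$$\mathcal E=\frac1K\Big\|\frac12\sum_{j,l}W_{jl}P_jP_l\Big\|,\qquad W_{jl}:=\operatorname{sgn}(l-j).$$

If $\zeta^K=-1$, then $(\zeta^j)_j$ is an eigenvector of $W$ with eigenvalue $(1+\zeta)/(1-\zeta)$. So the eigenvalues of $W$ are $\pm i\sigma_u$, where $\sigma_u=\cot\frac{(2u-1)\pi}{2K}$ for $u=1,\dots,K/2$.

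Bring $W$ to its real normal form by an orthogonal change of basis. The operator inside the norm becomes $\sum_u\sigma_uP'_{2u-1}P'_{2u}$, where the $P'_j$ are again pairwise anticommuting Hermitian involutions.

The operators $iP'_{2u-1}P'_{2u}$ are commuting involutions, and conjugation by $P'_{2u}$ changes the sign of only the $u$th one. Hence all sign patterns occur among their joint eigenvalues. Since $\cot$ is decreasing,

$$\mathcal E=\frac1K\sum_u\sigma_u\ge\frac1\pi\int_{\pi/(2K)}^{\pi/2}\cot\theta\,d\theta\ge\frac1\pi\ln\frac{2K}\pi.$$

**Q.E.D.**

**Proof of Proposition 2.1, part 2.** Let

$$F=\big(\tfrac12(II+IZ+ZI-ZZ)\big)^{\otimes m},\qquad H=\tfrac1{\sqrt2}(X+Y)\otimes F.$$

The operator $F$ is a product of controlled-$Z$ gates, so $\|H\|=1$. The Hamiltonian has $K=2^{2m+1}$ terms, each with coefficient $\pm K^{-1/2}$. Hence $\lambda=\sqrt K$.

In $\alpha_p$, keep only the tuples in which $H_{j_0}$ begins with $X$ and all other terms begin with $Y$. Since $\|\operatorname{ad}_Y^pX\|=2^p$, these tuples contribute $2^p(\lambda/2)^{p+1}=\lambda^{p+1}/2$.

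Now order the terms in four groups: positive $X$ terms, positive $Y$ terms, negative $X$ terms and negative $Y$ terms. Terms within a group commute. Restrict to the invariant subspace on which the last $2m$ qubits are all $|0\rangle$. There the four groups sum to $uX$, $uY$, $-u'X$ and $-u'Y$, where $u+u'=\lambda/2$. Therefore $\sum_{j<l}[H_l,H_j]$ restricts to $(u^2+u'^2)[Y,X]$, and

$$\mathcal E\ge u^2+u'^2\ge\frac{(u+u')^2}2=\frac K8.$$

**Q.E.D.**
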